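\documentclass[final]{siamltex}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{remark}[theorem]{Remark}

\def\cH{\mathcal{H}}
\def\cR{\mathcal{R}}
\def\RR{\mathbb{R}}
\def\epsilon{\varepsilon}
\def\ev{\mathrm{ev}}
\def\res{\mathrm{res}}
\def\dist{\mathrm{dist}}
\def\area{\mathrm{area}}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\title{Stable Frame Reconstruction up to the Singleton Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let a signal in an $n$-dimensional real Hilbert space be encoded by $N$ frame coefficients, of which $s$ are lost, $t$ are falsified at unknown positions, and the rest are noisy. Recovery cannot be guaranteed unless $s+2t\le N-n$. The classical algebraic methods reach this limit but amplify noise exponentially, and the known stable polynomial-time methods miss it by a constant factor.

In this paper, we construct Parseval frames with a polynomial-time reconstruction that succeeds for every pattern of damage with $s+2t\le N-n-\epsilon N$. The noise amplification depends only on $\epsilon$. Dually, all $t$-sparse vectors in $\RR^N$ can be recovered stably and in polynomial time from $2t+\epsilon N$ measurements. The construction is deterministic if the error is measured in $\ell_q$ with $q<2$. It also gives deterministic frames in which any $n+\epsilon N$ vectors have condition number $N^{o(1)}$. The frames come from Goppa codes on hyperbolic surfaces that are glued from identical local pieces along an expander graph.
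\end{abstract}

\section{Introduction}
A frame describes a signal by more coefficients than its dimension, and the surplus is meant to protect the signal when coefficients are damaged. Casazza, Kutyniok, and Li \cite{CKL} developed fusion frames as a model for networks in which the coefficients are collected by many unreliable devices. Their aim was reconstruction that is both efficient and robust, and they gave an iterative algorithm and estimates for small perturbations. The loss of subspaces and of local frame vectors was studied in \cite{CK}.

Behind this work lies a quantitative question. How much damage can a given amount of redundancy repair, if the repair has to be stable and computationally feasible? We answer it up to an arbitrarily small fraction of the coefficients.

\subsection{Lost and False Sensor Data}
Suppose that $N$ sensors each measure one linear functional of a signal of dimension $n$. Of these, $s$ fall silent, and $t$ others, whose identity is unknown, report arbitrary values. The remaining reports are noisy. Failures in a network tend to occur in clusters, so we assume nothing about their positions.

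Some nonzero signal is annihilated by $n-1$ of the functionals. If $s+2t>N-n$, this signal and the zero signal can produce the same data. Hence the {\em Singleton bound}
\begin{equation}\label{eq:singleton}
s+2t\le N-n
\end{equation}
is necessary even without noise. Its dual form says that at least $2t$ linear measurements are needed to determine all $t$-sparse vectors.

\subsection{Known Reconstruction Methods}
Harmonic and Vandermonde frames attain \eqref{eq:singleton}, and they can be decoded like Reed--Solomon codes \cite{Wol,AT}. However, at fixed redundancy, the loss of a fixed fraction of consecutive vectors leaves a harmonic frame exponentially ill-conditioned \cite{Bar}.

Random frames are well-conditioned. Wang \cite{Wan} showed that any $n+\epsilon N$ vectors of a Gaussian frame have bounded condition number, which settles the case $t=0$. For $t>0$ the standard efficient method is $\ell_1$-minimization \cite{CT,CR}. It is stable, but it does not approach \eqref{eq:singleton}. For Gaussian frames it cannot correct all patterns of more than about $0.239N$ errors, however large the redundancy \cite{DMT}. In the dual setting, with $2<m\le N-2$ measurements, it cannot recover all $t$-sparse vectors for any matrix unless $m\ge 3t-1$ \cite{MS,Don}. Spatially coupled matrices with message passing reach the information-theoretic limit for signals that follow a known distribution \cite{KMSSZ,DJM}, but this guarantee is not uniform over all signals.

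For deterministic frames, even the case $t=0$ has been open. Fickus and Mixon \cite{FM} introduced numerically erasure-robust frames, and for a fixed erasure rate their deterministic examples need on the order of $n^2$ vectors; see also \cite{FJMP}. The explicit subspaces of Guruswami, Lee, and Razborov \cite{GLR} and of Karnin \cite{Kar} have bounded redundancy, but their guarantees cover only a small fraction of damaged coefficients.

\subsection{Frames from Expander Surfaces}
We show that stability and efficiency are compatible with the Singleton bound. For every $\epsilon>0$ we construct Parseval frames and a polynomial-time algorithm which, whenever
\begin{equation}\label{eq:budget}
s+2t\le N-n-\epsilon N,
\end{equation}
recovers every signal with an error of at most $C(\epsilon)$ times the norm of the noise (Theorem \ref{thm:main}). For any fixed ratio $t/N<1/2$, it follows that slightly more than $2t$ measurements suffice for uniform, stable, polynomial-time recovery of $t$-sparse vectors (Corollary \ref{cor:cs}). To our knowledge, neither statement was known even for random constructions. We also obtain a deterministic version of Wang's theorem with a subpolynomial loss (Corollary \ref{cor:erasure}).

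Our frame coefficients are values of holomorphic differentials on a Riemann surface, as in Goppa's codes \cite{Gop}. A differential has few zeros, and this gives \eqref{eq:budget} when there is no noise. The new ingredient is Theorem \ref{thm:steady}: on a surface with a spectral gap, a differential also has few {\em small} sample values, with constants that do not depend on the size of the surface.

Several other ingredients are borrowed. Surfaces modeled on cubic graphs were studied by Buser \cite{Bus}. The principle that a spectral gap restricts the holomorphic objects on a surface appears in the gonality bounds of \cite{LY,EHK}. Our algorithm uses an error locator in the manner of Welch and Berlekamp \cite{WB} and, for curves, Skorobogatov and Vl\u{a}du\c{t} \cite{SV}. Algebraic decoding of noisy real data was considered for polynomials in \cite{AK,GZ}. The final step is $\ell_1$-decoding as in \cite{CT}.

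\subsection{Contents}
Section \ref{sec:review} fixes notation and states the published results that we use. In Section \ref{sec:surfaces} we construct the surfaces and prove the estimate on small values. Section \ref{sec:reconstruction} contains the algorithm and the main theorem. Section \ref{sec:robustness} gives the consequences for erasures, fusion frames, and sparse recovery. The last section discusses limitations.

\section{Review of Frames and Notation}
\label{sec:review}

A family $\{f_i\}_{i=1}^N$ in a Hilbert space $\cH$ is a {\em frame} with bounds $A,B>0$ if $A\|x\|^2\le\sum_i|\ip{x}{f_i}|^2\le B\|x\|^2$ for all $x\in\cH$, and it is a {\em Parseval frame} if $A=B=1$. We write $\pi_V$ for the orthogonal projection onto $V$. Every subspace $\cH\subset\RR^N$ carries the Parseval frame $f_i=\pi_\cH e_i$, for which $\ip{x}{f_i}=x_i$. We will specify frames in this way. A family of weighted subspaces $\{(W_i,v_i)\}$ is a {\em Parseval fusion frame} if $\sum_i v_i^2\pi_{W_i}=\mathrm{Id}$.

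Let $[N]=\{1,\dots,N\}$. For $x,y\in\RR^N$, we write $xy$ for the coordinatewise product and $x_B$ for the restriction to $B\subset[N]$. The moduli of the entries of $x$ in decreasing order are $x_1^*\ge\dots\ge x_N^*$. Thus $x^*_{N-m}\le\nu$ means that more than $m$ entries have modulus at most $\nu$. For any vector $z$, the sum of the moduli of all but its $t$ largest entries is denoted by $\sigma_t(z)$.

The normalized norms $|x|_q=N^{-1/q}\|x\|_q$ increase with $q$. H\"older's inequality gives
\begin{equation}\label{eq:holder}
\|x_B\|_1\le N\,(|B|/N)^{1/3}\,|x|_q\qquad\mbox{for } q\ge 3/2.
\end{equation}
For $1\le q\le2$, the {\em distortion} of a nonzero subspace $K\subset\RR^N$ is
\[
D_q(K)=\max_{0\ne x\in K}|x|_q/|x|_1\in[1,\sqrt N].
\]

\begin{theorem}\label{thm:sections}
Fix $0<\eta<1/2$. For large $N$, a subspace $K\subset\RR^N$ of codimension at most $\eta N$ can be obtained in each of the following ways.
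\begin{enumerate}
\item[(i)] {\rm(\cite{Kas,GG}; see \cite[Sec.~2]{GLR})} As the kernel of a random $\lfloor\eta N\rfloor\times N$ sign matrix. With probability $1-o(1)$, $D_2(K)=O(\sqrt{\eta^{-1}\log\eta^{-1}})$.
\item[(ii)] {\rm(\cite[Thm.~1.1]{GLR})} In deterministic polynomial time, with
$D_2(K)\le(\eta^{-1}\log\log N)^{O(\log\log N)}$.
\item[(iii)] {\rm(\cite{Kar})} For fixed $1<q<2$, in deterministic polynomial time, with $D_q(K)$ bounded in terms of $q$ and $\eta$ only.
\end{enumerate}
\end{theorem}

We also use that, for every large even $M$, a simple $3$-regular graph on $M$ vertices with second adjacency eigenvalue at most $2.9$ can be constructed in deterministic polynomial time \cite{Alo}.

Algorithms represent subspaces by rational bases, and running times count bit operations. Parameters that are called fixed may enter the exponents of running times. The constants in $O(\cdot)$ are absolute unless a subscript indicates otherwise.

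\section{Frames from Expander Surfaces}
\label{sec:surfaces}

In this section we introduce a quantitative form of the property of having few zeros. We then construct spaces of almost the largest possible dimension that have this property and behave well under multiplication.

\subsection{Definition and Basic Properties}

\begin{definition}
Let $0\le m<N$ and $R,b\ge1$. A subspace $V\subset\RR^N$ is {\em $(m,R,b)$-steady} if
\[
x_j^*\le R\,(N/j)^b\,x^*_{N-m}\qquad\mbox{for all } x\in V \mbox{ and } j\in[N].
\]
\end{definition}

In a steady space, a vector with more than $m$ small entries is small at almost all positions. It may still have a few high peaks, and these are removed by intersecting with a subspace of low distortion.

\begin{proposition}\label{prop:basic}
Let $V$ be $(m,R,b)$-steady.
\begin{enumerate}
\item[(i)] If $\|\pi_{V'}-\pi_V\|\le\xi\le(4RN^{b+1/2})^{-1}$, then $V'$ is $(m,3R,b)$-steady.
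\item[(ii)] If $3/2\le q\le2$ and $D=D_q(K)$, then every $x\in V\cap K$ satisfies
\[
x^*_{N-m}\ge\gamma|x|_q,\qquad\mbox{where }\gamma=R^{-1}(2D)^{-3b-1}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i). Let $x'\in V'$, $x=\pi_Vx'$, and $\mu=x^*_{N-m}$. Then
\[
\|x'-x\|_2\le\xi\|x'\|_2\le2\xi\|x\|_2\le2\xi RN^{b+1/2}\mu\le\mu/2.
\]
So each $(x')^*_j$ differs from $x_j^*$ by at most $\mu/2$. Hence $(x')^*_{N-m}\ge\mu/2$ and $(x')_j^*\le\frac32R(N/j)^b\mu$.

(ii). Let $|x|_q=1$, so that $\|x\|_1\ge N/D$, and put $j=\lceil N/(2D)^3\rceil$. By \eqref{eq:holder}, the $j-1$ largest entries contribute at most $N/(2D)$ to $\|x\|_1$. Therefore $1/(2D)\le x_j^*\le R(2D)^{3b}x^*_{N-m}$.
\end{proof}

\subsection{Gluing the Local Pieces}

Fix an integer $d\ge2$, let $N$ be large, and let $M$ be the least even integer with $dM\ge N$. Take the $3$-regular graph on $M$ vertices from Section \ref{sec:review}.

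Let $P$ be the regular right-angled hexagon in the hyperbolic plane. It has area $\pi$. Color its sides alternately red and blue. Take an oriented copy $P_v$ for each vertex $v$, and assign its red sides to the three edges at $v$. For each edge, glue the two corresponding red sides isometrically, respecting the orientations of the hexagons. The result is an oriented hyperbolic surface whose geodesic boundary consists of the blue sides. Let $S$ be its double.

Then $S$ is a closed connected hyperbolic surface of area $2\pi M$, so its genus $g$ satisfies $2g-2=M$. The reflection $\tau$ that exchanges the two halves is an antiholomorphic isometry, and it fixes the blue sides pointwise. The two copies of $P_v$ form a pair of pants $S_v$.

The universal cover of $S$ is tiled by copies of $P$, four at each corner. The deck group acts freely and lies in the symmetry group of this tiling, which is a fixed cocompact discrete group. Hence the injectivity radius of $S$ is at least an absolute constant $r_0>0$.

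The next lemma is the standard transfer of a spectral gap from a graph to a surface.

\begin{lemma}\label{lem:gap}
There is an absolute constant $\Lambda\ge1$ such that $\int_Sw^2\le\Lambda\int_S|\nabla w|^2$ for every real Lipschitz function $w$ that vanishes on at least half of the area of $S$.
\end{lemma}

\begin{proof}
Let $w_v$ and $\bar w$ be the means of $w$ on $S_v$ and on $S$. For adjacent $u,v$, the compact connected surfaces $S_u\cup S_v$ belong to a fixed finite set of isometry types. Their Poincar\'e inequalities give
\[
\int_{S_v}(w-w_v)^2+(w_u-w_v)^2\le O(1)\int_{S_u\cup S_v}|\nabla w|^2.
\]
The eigenvalue bound gives $\sum_v(w_v-\bar w)^2\le10\sum_{uv}(w_u-w_v)^2$, where the last sum runs over the edges. Summing, we obtain $\int_S(w-\bar w)^2\le O(1)\int_S|\nabla w|^2$. Finally, Cauchy--Schwarz gives $\bar w^2\,\area(S)\le\frac12\int_S w^2$, and so $\int_S w^2\le2\int_S(w-\bar w)^2$.
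\end{proof}

On one blue side of each $P_v$, mark $d$ equally spaced points in the middle third. Keep $N$ of the marked points, $p_1,\dots,p_N$, and let $\omega_i$ be a unit vector at $p_i$ tangent to the blue side. Put $\rho=c/d$. We choose the absolute constant $c>0$ so small that $2\rho<\min\{1,r_0\}$ and the discs $B(p_i,2\rho)$ are pairwise disjoint.

For $k\ge2$, let $H_k$ be the space of holomorphic $k$-differentials on $S$. In a local coordinate with metric $\lambda(\zeta)|d\zeta|$, such a differential has the form $\phi=F(\zeta)\,d\zeta^k$, and its pointwise norm is $|\phi|=|F|\lambda^{-k}$. A nonzero $\phi$ has $k(2g-2)=kM$ zeros, counted with multiplicity. The Riemann--Roch theorem gives $\dim_{\mathbb C}H_k=(k-\frac12)M$; see \cite[Ch.~III]{FK}. Since the curvature is $-1$, the Laplacian of $S$ satisfies
\begin{equation}\label{eq:laplace}
\Delta\log|\phi|=-k\qquad\mbox{away from the zeros of }\phi.
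\end{equation}

We regard $\phi$ as a function of tangent vectors, and call it {\em real} if $\phi(\tau_*\omega)=\overline{\phi(\omega)}$ for all $\omega$. The real differentials are the fixed points of a conjugate-linear involution of $H_k$, so they form a real space of dimension $(k-\frac12)M$. Since $\tau_*\omega_i=\omega_i$, the vector $\ev(\phi)=(\phi(\omega_i))_{i=1}^N$ is real whenever $\phi$ is real. Also $|\phi(\omega_i)|=|\phi|(p_i)$. Define
\[
V_k=\{\ev(\phi):\phi\in H_k\mbox{ real}\}\subset\RR^N.
\]
Products of real differentials are real, and therefore
\begin{equation}\label{eq:product}
xy\in V_{k+\ell}\qquad\mbox{for all } x\in V_k,\ y\in V_\ell.
\end{equation}
We call $k$ {\em admissible} if $k\ge2$ and $(k+1)M<N$. This implies $k<d$.

\subsection{From Local to Global Bounds}

The following theorem is the central estimate. Its constants depend on the number $d$ of samples per piece, but not on the number of pieces.

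\begin{theorem}\label{thm:steady}
There are $R_0=\exp(O(d^3))$ and $b=O(d)$ such that $V_k$ is $((k+1)M,R_0,b)$-steady for every admissible $k$. Moreover, every real $\phi\in H_k$ satisfies
\begin{equation}\label{eq:sup}
\sup_S|\phi|\le R_0N^b\,\|\ev(\phi)\|_\infty .
\end{equation}
In particular, $\dim V_k=(k-\frac12)M$.
\end{theorem}

\begin{proof}
Let $\phi\ne0$ be real, and put $x=\ev(\phi)$, $u=\log|\phi|$, and $\kappa=\Lambda k$. After scaling $\phi$, we may assume that each of the sets $\{u\le0\}$ and $\{u\ge0\}$ has at least half of the area.

{\em Step 1: the distribution of $u$.} For $a\in\RR$ and $0<T\le\infty$, the function $w=\min\{(u-a)_+,T\}$ is Lipschitz and vanishes near the zeros of $\phi$. Integration by parts and \eqref{eq:laplace} give
\begin{equation}\label{eq:energy}
\int_S|\nabla w|^2=\int_S\ip{\nabla u}{\nabla w}=k\int_Sw.
\end{equation}
First take $a\ge0$ and $T=\infty$, and let $I(a)=\int_S(u-a)_+$. By Cauchy--Schwarz, Lemma \ref{lem:gap}, and \eqref{eq:energy},
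\[
I(a)^2\le\area\{u>a\}\int_Sw^2\le\kappa\,\area\{u>a\}\,I(a).
\]
Thus $I(0)\le\pi\kappa M$. Since $I'(a)=-\area\{u>a\}$ almost everywhere, we also have $I\le-\kappa I'$. It follows that
\begin{equation}\label{eq:upper}
I(a)\le\pi\kappa Me^{-a/\kappa}\qquad\mbox{for } a\ge0.
\end{equation}
Next take $T<\infty$ and $a=-T$. The function $T-w$ vanishes on $\{u\ge0\}$ and equals $T$ on $\{u\le-T\}$. Lemma \ref{lem:gap} and \eqref{eq:energy} give $T^2\,\area\{u\le-T\}\le\kappa\int_Sw\le2\pi\kappa MT$. Hence
\begin{equation}\label{eq:lower}
\area\{u\le-T\}\le2\pi\kappa M/T.
\end{equation}

{\em Step 2: large sample values.} For $p\in S$, define a function on $B(p,2\rho)$ by
\[
h_p=u+2k\log\cosh\big(\tfrac12\dist(p,\cdot)\big).
\]
The added term has Laplacian $k$, takes values in $[0,k]$, and vanishes at $p$. So $h_p$ is subharmonic, and it is harmonic away from the zeros of $\phi$. A hyperbolic disc of radius $\rho$ has area at least $\pi\rho^2$. The sub-mean inequality on such discs therefore gives
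\[
\sup_{B(p,\rho)}h_p\le a+k+\frac1{\pi\rho^2}\int_{B(p,2\rho)}(u-a)_+ .
\]
Put $A=2\Lambda/\rho^2$, and consider any family of points $p$ whose discs $B(p,2\rho)$ are disjoint. By \eqref{eq:upper}, for $a\ge0$,
\begin{equation}\label{eq:high}
\#\Big\{p:\sup_{B(p,\rho)}h_p>a+2k\Big\}\le\frac{I(a)}{\pi\rho^2k}\le\frac12AMe^{-a/\kappa}.
\end{equation}
For $a=\kappa\log(AN/j)$ the right-hand side is less than $j$. We apply this to the sample points, and then, with $j=1$, to a single arbitrary point. The result is
\begin{equation}\label{eq:large}
x_j^*\le e^{2k}(AN/j)^\kappa\qquad\mbox{and}\qquad\sup_S|\phi|\le e^{2k}(AN)^\kappa .
\end{equation}

{\em Step 3: small sample values.} Let
\[
T=\max\{2k+\kappa\log A,\ 16\kappa/\rho^2\}=O(d^3).
\]
At most $kM$ of the discs $B(p_i,\rho)$ contain a zero of $\phi$. By \eqref{eq:high}, the function $h_{p_i}$ exceeds $T$ somewhere on $B(p_i,\rho)$ for at most $M/2$ indices. For every other index, $T-h_{p_i}$ is a nonnegative harmonic function on $B(p_i,\rho)$.

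In the disc model centered at $p_i$, the Euclidean radii of $B(p_i,\rho/2)$ and $B(p_i,\rho)$ have ratio $\tanh(\rho/4)/\tanh(\rho/2)\le3/5$. Harnack's inequality thus gives
\[
T-h_{p_i}\ge\tfrac14\big(T-u(p_i)\big)\qquad\mbox{on } B(p_i,\rho/2).
\]
If $u(p_i)\le-7T$, then $u\le h_{p_i}\le-T$ on this smaller disc, whose area is at least $\pi\rho^2/4$. By \eqref{eq:lower}, this happens for at most $8\kappa M/(\rho^2T)\le M/2$ indices.

Altogether, $|x_i|>e^{-7T}$ for all but at most $(k+1)M$ indices, so $x^*_{N-(k+1)M}>e^{-7T}$. Together with \eqref{eq:large}, this proves steadiness and \eqref{eq:sup}, with $b=\Lambda d$ and with $R_0$ the largest value of $e^{7T+2k}A^\kappa$ for $k<d$. By \eqref{eq:sup}, the map $\ev$ is injective on real differentials, which gives the dimension.
\end{proof}

\subsection{Matrix Representation}

For computation we replace the spaces $V_k$ by rational approximations.

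\begin{proposition}\label{prop:compute}
Fix $d$ and $a>0$. For each admissible $k$, a rational subspace $U_k\subset\RR^N$ with $\|\pi_{U_k}-\pi_{V_k}\|\le N^{-a}$ can be computed in deterministic polynomial time.
\end{proposition}

\begin{proof}
Give $H_k$ the $L^2$ inner product and let $G=\ev\circ\ev^*$. The space $H_k$ has an orthonormal basis of real differentials, so $G$ is a real matrix, and its range in $\RR^N$ is $V_k$. By \eqref{eq:sup}, its nonzero eigenvalues are at least $N^{-O_d(1)}$.

To find the $j$th column, write $S=\Gamma\backslash\mathbb D$ so that $\omega_j$ lifts to the vector $1/2$ at the origin. The Poincar\'e series $\Theta=\sum_{\psi\in\Gamma}\psi'(\zeta)^k\,d\zeta^k$ belongs to $H_k$. For $\phi=F\,d\zeta^k\in H_k$, unfolding gives
\[
\ip{\phi}{\Theta}=\int_{\mathbb D}F(\zeta)\Big(\frac{1-|\zeta|^2}{2}\Big)^{2k-2}\,d\mathrm{Re}\,\zeta\;d\mathrm{Im}\,\zeta .
\]
By the mean value property, this equals $c_k^{-1}\phi(\omega_j)$ for a constant $c_k>0$ depending only on $k$. Hence
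\[
G_{ij}=c_k\Theta(\omega_i)=c_k\sum_{(\zeta,\dot\zeta)}\dot\zeta^{\,k},
\]
where the sum runs over all lifts of $\omega_i$, with base point $\zeta$ and vector part $\dot\zeta$.

Here $|\dot\zeta|=(1-|\zeta|^2)/2\le2e^{-\dist(0,\zeta)}$. The base points are $2r_0$-separated, so $O(e^r)$ of them lie within distance $r$ of the origin. Since $k\ge2$, the entries of $G$ are $O_d(1)$, and omitting the lifts beyond distance $r$ changes each entry by $O_d(e^{-r})$.

Each of the remaining lifts is reached by a chain of $O(r)$ adjacent hexagons. We enumerate the $e^{O(r)}$ such chains and follow each of them both in $\mathbb D$ and in $S$. Repeated lifts are recognized by the separation. Taking $r$ to be a large multiple of $\log N$, we obtain $G/c_k$ to any fixed inverse polynomial accuracy in polynomial time. Because the nonzero eigenvalues are bounded below by an inverse polynomial, we can then compute an orthonormal basis of the range to such accuracy. Let $U_k$ be the span of the rounded basis.
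\end{proof}

Put $R=3R_0$ and $\xi=N^{-a}$, where $a\ge b+1$ will be chosen later. For large $N$, Proposition \ref{prop:basic}(i) shows that
\begin{equation}\label{eq:U}
U_k\mbox{ is }((k+1)M,R,b)\mbox{-steady}\qquad\mbox{and}\qquad\dim U_k=(k-\tfrac12)M.
\end{equation}
If $k$, $\ell$, and $k+\ell$ are admissible, then also
\begin{equation}\label{eq:approxproduct}
\dist(Ex,U_{k+\ell})\le3\xi\|E\|_2\|x\|_2\qquad\mbox{for } E\in U_\ell,\ x\in U_k.
\end{equation}
To see this, project $E$ onto $V_\ell$ and $x$ onto $V_k$, apply \eqref{eq:product}, and project the product onto $U_{k+\ell}$. Each of the three projections moves the product by at most $\xi\|E\|_2\|x\|_2$.

\section{Reconstruction from Damaged Coefficients}
\label{sec:reconstruction}

We now define the frame. We first analyze a single round of reconstruction, and then iterate it to remove the effect of the rounding in Proposition \ref{prop:compute}.

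\subsection{The Frame and One Round of Reconstruction}
\label{subsec:round}

Fix $0<\epsilon<1$ and $3/2\le q\le2$, and let $d=\lceil10/\epsilon\rceil$. Since $M<N/d+2$, for large $N$ we have
\[
N/d\le M\le\epsilon N/9 .
\]
Let $K$ be a subspace from Theorem \ref{thm:sections} with $\eta=1/(2d)$, and put $D=D_q(K)$. Given $1\le n\le(1-\epsilon)N$, set $k=\lceil n/M\rceil+1$. This value is admissible, and $\dim(U_k\cap K)\ge(k-1)M\ge n$. Let
\[
\cH\subset U_k\cap K
\]
be any rational subspace of dimension $n$. Our frame is $f_i=\pi_\cH e_i$. By Proposition \ref{prop:basic}(ii), with $\gamma=R^{-1}(2D)^{-3b-1}$,
\begin{equation}\label{eq:flat}
\#\{i:|x_i|<\gamma|x|_q\}\le(k+1)M\qquad\mbox{for all } x\in\cH.
\end{equation}

Let $\Omega\subset[N]$ be the set of indices whose coefficients arrive, let $s=N-|\Omega|$, and let $t\ge0$ be the largest integer that satisfies \eqref{eq:budget}. Put $\ell=\lceil t/M\rceil+3$. Then
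\begin{equation}\label{eq:counts}
|\Omega|\ge n+2t+9M,\qquad kM<n+2M,\qquad t+3M\le\ell M<t+4M.
\end{equation}
In particular, $\ell$ and $k+\ell$ are admissible.

For data $y\in\RR^\Omega$ and $E\in U_\ell$, define the residual
\[
\res(E)=\min_{Q\in U_{k+\ell}}\|E_\Omega\,y-Q_\Omega\|_2 .
\]
Let $\theta\ge0$ be the least number such that $\res(E)\le\theta\|E\|_2$ holds on some $M$-dimensional subspace of $U_\ell$. One round consists of three steps.
\begin{enumerate}
\item Find an $M$-dimensional subspace $L\subset U_\ell$ on which $\res(E)\le2\theta\|E\|_2$.
\item Find a vertex $E$ of the polytope $L\cap[-1,1]^N$. Choose $(\ell+1)M$ indices in $[N]$ at which $|E_i|$ is smallest, and let $\Omega'$ consist of the indices of $\Omega$ that were not chosen.
\item Return a vector $\cR(y)\in\cH$ that minimizes $\|(y-\cR(y))_{\Omega'}\|_1$.
\end{enumerate}
By \eqref{eq:counts},
\begin{equation}\label{eq:enough}
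|\Omega'|>n+4M>(k+2)M.
\end{equation}

The first two steps discard almost all of the large errors.

\begin{proposition}\label{prop:locate}
Let $y=x_\Omega+z$ with $x\in\cH$, and put $\nu=\sigma_t(z)/M+3\xi\|x\|_2$. For every $0<\beta<1$, all but at most $2\beta N$ indices $i\in\Omega'$ satisfy
\[
|z_i|\le7R^2d^{b+1}\beta^{-b}\nu .
\]
\end{proposition}

\begin{proof}
The set $B=\{i\in\Omega:|z_i|>\sigma_t(z)/M\}$ has at most $t+M$ elements. Since $\dim U_\ell\ge t+2M$, the vectors $E_0\in U_\ell$ that vanish on $B$ form a space of dimension at least $M$. Each of them satisfies $\|(E_0)_\Omega z\|_2\le\|E_0\|_2\,\sigma_t(z)/M$. By \eqref{eq:approxproduct}, $\res(E_0)\le\nu\|E_0\|_2$. Hence $\theta\le\nu$.

The vector $E$ from the second step has $\|E\|_2\le\sqrt N$. So there are $Q,Q'\in U_{k+\ell}$ with
\[
\|E_\Omega y-Q_\Omega\|_2\le2\nu\sqrt N\qquad\mbox{and}\qquad\|Ex-Q'\|_2\le\nu\sqrt N .
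\]
Their difference $h=Q-Q'\in U_{k+\ell}$ satisfies
\begin{equation}\label{eq:h}
\|E_\Omega z-h_\Omega\|_2\le3\nu\sqrt N .
\end{equation}
On $\Omega\setminus B$ we have $|E_iz_i|\le\nu$, and therefore $\|h_{\Omega\setminus B}\|_2\le4\nu\sqrt N$. At most $N/d\le M$ entries of $h_{\Omega\setminus B}$ can exceed $4\nu\sqrt d$ in modulus. By \eqref{eq:counts}, the number of its other entries is at least
\[
|\Omega|-(t+M)-M\ge n+t+7M>(k+\ell+1)M.
\]
The steadiness of $U_{k+\ell}$, with $j=\lceil\beta N\rceil$, now shows that $|h_i|\le4R\beta^{-b}\nu\sqrt d$ for all but at most $\beta N$ indices in $[N]$. This conclusion includes the indices in $B$.

By \eqref{eq:h}, $|E_iz_i-h_i|\le3\nu/\sqrt\beta$ for all but at most $\beta N$ indices in $\Omega$. Consequently,
\[
|E_iz_i|\le7Rd\beta^{-b}\nu
\]
for all but at most $2\beta N$ indices in $\Omega$.

It remains to bound $|E_i|$ from below. A vertex of an $M$-dimensional section of the cube has at least $M$ entries of modulus one. The steadiness of $U_\ell$, with $j=M$, gives $1\le Rd^bE^*_{N-(\ell+1)M}$. Hence $|E_i|\ge R^{-1}d^{-b}$ for all $i\in\Omega'$.
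\end{proof}

The third step corrects the few large errors that remain.

\begin{proposition}\label{prop:round}
With the notation of Proposition \ref{prop:locate},
\[
|\cR(y)-x|_q\le C_1\nu,\qquad\mbox{where } C_1=\exp(O(d^4))\,D^{O(d^2)}
\]
does not depend on $\xi$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:locate} with $\beta=\frac12(\gamma/(4d))^3$. Let $B'\subset\Omega'$ be the exceptional set, and let $\nu'=7R^2d^{b+1}\beta^{-b}\nu$. Put $e=\cR(y)-x\in\cH$. Minimality gives $\|(z-e)_{\Omega'}\|_1\le\|z_{\Omega'}\|_1$. Splitting $\Omega'$ into $B'$ and its complement and using the triangle inequality, we obtain
\[
\|e_{\Omega'}\|_1\le2\|e_{B'}\|_1+2\|z_{\Omega'\setminus B'}\|_1\le\frac{\gamma N}{2d}|e|_q+2N\nu',
\]
where the last step uses \eqref{eq:holder}. On the other hand, \eqref{eq:flat} and \eqref{eq:enough} give
\[
\|e_{\Omega'}\|_1\ge M\gamma|e|_q\ge\frac{\gamma N}{d}|e|_q .
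\]
Thus $|e|_q\le4d\nu'/\gamma$, and we may take $C_1=28R^2d^{b+2}\beta^{-b}/\gamma$. The stated bound follows from $R=\exp(O(d^3))$ and $b=O(d)$.
\end{proof}

\subsection{Iterative Reconstruction}

We can now prove the main result. The vector $z$ below contains both the false values and the noise, and its $t$ largest entries do not affect the bound.

\begin{theorem}\label{thm:main}
Fix $0<\epsilon<1$ and $1\le q\le2$. There is a constant $C=C(\epsilon,q)$ such that, for all large $N$ and all $1\le n\le(1-\epsilon)N$, there are an $n$-dimensional subspace $\cH\subset\RR^N$, with Parseval frame $f_i=\pi_\cH e_i$, and an algorithm with the following property.

Let $\Omega\subset[N]$ omit $s$ indices, and let $t\ge0$ be an integer with $s+2t\le N-n-\epsilon N$. For every $x\in\cH$ and $z\in\RR^\Omega$, the algorithm takes $\Omega$, the data
\[
y_i=\ip{x}{f_i}+z_i\qquad(i\in\Omega),
\]
and an integer $r\ge0$, and returns $\hat x\in\cH$ with
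\begin{equation}\label{eq:main}
\|\hat x-x\|_q\le C\,N^{1/q-1}\sigma_t(z)+2^{-r}\|x\|_2 .
\end{equation}
For rational $y$, its running time is polynomial in $N$, $r$, and the bit length of $y$. The frame and the data used by the algorithm can be constructed as follows.
\begin{enumerate}
\item[(i)] If $q<2$, in deterministic polynomial time.
\item[(ii)] If $q=2$, in randomized polynomial time, with $C=\exp(O(\epsilon^{-4}))$. With probability $1-o(1)$, the result works for all $\Omega$, $x$, and $z$ simultaneously.
\item[(iii)] If $q=2$, also in deterministic polynomial time, provided that $C$ is replaced by $(\log N)^{O_\epsilon(\log\log\log N)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $\sigma_t(z)$ decreases with $t$, we may take $t$ to be maximal. Suppose first that $q\ge3/2$, and use the construction of Section \ref{subsec:round}. We always have $D\le\sqrt N$, so $C_1\le N^{O_\epsilon(1)}$. We can therefore choose the exponent $a$ in $\xi=N^{-a}$, depending only on $\epsilon$, so that $3C_1\xi N\le1/2$. Define
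\[
x^{(0)}=0,\qquad x^{(j+1)}=x^{(j)}+\cR\big(y-x^{(j)}_\Omega\big).
\]
The input of $\cR$ is $(x-x^{(j)})_\Omega+z$. Proposition \ref{prop:round} and the inequality $\|\cdot\|_2\le N|\cdot|_q$ give
\[
|x^{(j+1)}-x|_q\le C_1d\,\sigma_t(z)/N+\tfrac12|x^{(j)}-x|_q .
\]
By induction,
\[
|x^{(j)}-x|_q\le2C_1d\,\sigma_t(z)/N+2^{-j}|x|_2 .
\]
For $q<3/2$ we use the construction for the exponent $3/2$, and the last estimate remains valid because $|\cdot|_q\le|\cdot|_{3/2}$. Multiplying by $N^{1/q}$ and taking $j=r+\lceil\log_2N\rceil$ proves \eqref{eq:main} with $C=2C_1d$. Statements (i)--(iii) follow from Proposition \ref{prop:compute} and parts (iii), (i), and (ii) of Theorem \ref{thm:sections}, respectively.

We now check the running time. The function $\res(E)^2$ is a rational quadratic form on $U_\ell$, and $\theta^2$ is its $M$th smallest eigenvalue relative to $\|E\|_2^2$. For rational $\mu$, we can diagonalize $\res(E)^2-\mu\|E\|_2^2$ by a rational congruence. There are at least $M$ nonpositive diagonal entries exactly when $\mu\ge\theta^2$, and the corresponding basis vectors then span a space on which $\res(E)^2\le\mu\|E\|_2^2$. If $\theta\ne0$, then $|\log\theta|$ is bounded by a polynomial in the input length. So the first step is completed by trying $\mu=0$ and then polynomially many powers of $2$ in increasing order.

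The second and third steps are linear programs. In the third, restriction to $\Omega'$ is injective on $\cH$, so we may choose a basic solution, which agrees with the current data at $n$ linearly independent positions. This solution is the image of the current data under a rational matrix of bit length polynomial in $N$. Bit lengths therefore grow only additively from one round to the next.
\end{proof}

\section{Robustness of Frames and Fusion Frames}
\label{sec:robustness}

The guarantees above depend only on how many coefficients are damaged. They hold however the sensors are grouped into sub-networks, and whether whole groups or single sensors fail. We record three consequences.

\subsection{Erasure of Frame Vectors}

\begin{corollary}\label{cor:erasure}
Fix $0<\epsilon<1$. For large $N$ and $1\le n\le(1-\epsilon)N$, one can construct in deterministic polynomial time a Parseval frame of $N$ vectors for an $n$-dimensional real Hilbert space such that every subfamily of at least $n+\epsilon N$ vectors is a frame with bounds
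\[
(\log N)^{-O_\epsilon(\log\log\log N)}\qquad\mbox{and}\qquad 1 .
\]
\end{corollary}

\begin{proof}
Use Section \ref{subsec:round} with $q=2$ and the subspace $K$ from Theorem \ref{thm:sections}(ii). If $|\Omega|\ge n+\epsilon N$, then $|\Omega|\ge(k+2)M$. By \eqref{eq:flat},
\[
\sum_{i\in\Omega}|\ip{x}{f_i}|^2\ge M\gamma^2|x|_2^2\ge\frac{\gamma^2}{d}\|x\|_2^2 ,
\]
and $\gamma^{-1}=R(2D)^{3b+1}$ has the required size.
\end{proof}

\begin{remark}
{\rm A slack proportional to the redundancy is necessary for bounds that are independent of the dimension. In any Parseval frame, choose $n-1$ vectors and a unit vector $x$ orthogonal to them. For $0\le j\le N-n$, add the $j+1$ other frame vectors at which $x$ has the smallest coefficients. The resulting family of $n+j$ vectors has lower frame bound at most $(j+1)/(N-n+1)$.}
\end{remark}

\subsection{Loss and Corruption of Subspaces}

\begin{corollary}
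Take $\cH$, $\{f_i\}$, and $C$ from Theorem \ref{thm:main} with $q=2$, and let $p\ge1$ be an integer. The subspaces $W_i=\mathrm{span}\{f_i\}\otimes\RR^p$ with weights $v_i=\|f_i\|_2$, where zero terms are omitted, form a Parseval fusion frame for $\cH\otimes\RR^p$.

Suppose that $s$ of the vectors $v_i\pi_{W_i}X$ are lost, $t$ are replaced by arbitrary elements of $W_i$, and the others are received with errors $z_i\in W_i$. If \eqref{eq:budget} holds, then $X$ can be reconstructed in polynomial time with error at most
\[
C\Big(\sum_i\|z_i\|^2\Big)^{1/2}+2^{-r}\|X\| .
\]
\end{corollary}

\begin{proof}
We have $\sum_iv_i^2\pi_{W_i}=\sum_if_if_i^T\otimes\mathrm{Id}=\mathrm{Id}$. Write $X=(x^1,\dots,x^p)$. Under the natural isometry between $W_i$ and $\RR^p$, the vector $v_i\pi_{W_i}X$ becomes $(\ip{x^1}{f_i},\dots,\ip{x^p}{f_i})$. Apply Theorem \ref{thm:main} to each component. In \eqref{eq:main}, the quantity $N^{-1/2}\sigma_t$ is at most the Euclidean norm of that component's noise on the uncorrupted indices. Minkowski's inequality finishes the proof.
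\end{proof}

\subsection{Recovery of Sparse Signals}

\begin{corollary}\label{cor:cs}
Fix $0<\epsilon<1$ and $1\le q\le2$. For large $N$ and integers $t\ge0$ and $m$ with $2t+\epsilon N\le m<N$, there are an $m\times N$ matrix $A$ with $\|A\|\le1$ and a polynomial-time algorithm with the following property. For all $v\in\RR^N$ and $w\in\RR^m$, the algorithm computes from $Av+w$ and $r$ a vector $\hat v$ with
\[
\|\hat v-v\|_q\le CN^{1/q-1}\sigma_t(v)+2(C+1)N^{1/q-1/2}\|w\|_2+2^{-r}\|v\|_2 .
\]
The constant $C$ and the time needed to construct $A$ are as in Theorem \ref{thm:main}.
\end{corollary}

\begin{proof}
Take $n=N-m$ in Theorem \ref{thm:main}. Let $A$ be a rational matrix with kernel $\cH$ whose rows are orthogonal and have lengths in $[1/2,1]$. Its pseudoinverse satisfies $\|A^+\|\le2$. Put
\[
y=A^+(Av+w)=x+z,\qquad\mbox{where } x=-\pi_\cH v\mbox{ and } z=v+A^+w .
\]
Then $\sigma_t(z)\le\sigma_t(v)+2\sqrt N\|w\|_2$ and $\|x\|_2\le\|v\|_2$. Compute $\hat x$ from $y$ with $s=0$, and return $\hat v=y-\hat x$. Since $\hat v-v=(x-\hat x)+A^+w$, the claim follows from \eqref{eq:main}.
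\end{proof}

In particular, fix $\delta>0$ and let $t\ge\delta N$. Replacing $\epsilon$ by $\epsilon\delta$, we see that $m=\lceil(2+\epsilon)t\rceil$ measurements suffice whenever $m<N$, with constants independent of $N$. Fewer than $2t$ measurements never suffice.

\section{Discussion}

At bounded redundancy, requiring a reconstruction to be stable and to run in polynomial time costs only an arbitrarily small fraction of the Singleton bound. The construction follows the local-to-global pattern of fusion frames. Each piece of the surface carries a bounded number of samples, and the spectral gap of the gluing graph turns local estimates into a global one.

The result is asymptotic. The constant $\exp(O(\epsilon^{-4}))$ is far too large for practical use, and our algorithm is centralized rather than distributed. Corollary \ref{cor:cs} gives about $2t$ measurements only when $t$ is proportional to $N$. Finally, for $q=2$ we do not obtain a deterministic construction with a constant independent of $N$. The only obstacle there is the distortion of $K$, and any better explicit Euclidean section of $\ell_1^N$ with small codimension improves Theorem \ref{thm:main}(iii) and Corollary \ref{cor:erasure} directly.

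\begin{thebibliography}{99}

\bibitem{AT} M. Ak\c{c}akaya and V. Tarokh, {\em A frame construction and a universal distortion bound for sparse representations}, IEEE Trans. Signal Process., 56 (2008).

\bibitem{Alo} N. Alon, {\em Explicit expanders of every degree and size}, Combinatorica, 41 (2021).

\bibitem{AK} S. Arora and S. Khot, {\em Fitting algebraic curves to noisy data}, J. Comput. System Sci., 67 (2003).

\bibitem{Bar} A. H. Barnett, {\em How exponentially ill-conditioned are contiguous submatrices of the Fourier matrix?}, SIAM Rev., 64 (2022).

\bibitem{Bus} P. Buser, {\em Cubic graphs and the first eigenvalue of a Riemann surface}, Math. Z., 162 (1978).

\bibitem{CR} E. J. Cand\`es and P. A. Randall, {\em Highly robust error correction by convex programming}, IEEE Trans. Inform. Theory, 54 (2008).

\bibitem{CT} E. J. Cand\`es and T. Tao, {\em Decoding by linear programming}, IEEE Trans. Inform. Theory, 51 (2005).

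\bibitem{CK} P. G. Casazza and G. Kutyniok, {\em Robustness of fusion frames under erasures of subspaces and of local frame vectors}, Contemp. Math., 464 (2008).

\bibitem{CKL} P. G. Casazza, G. Kutyniok, and S. Li, {\em Fusion frames and distributed processing}, Appl. Comput. Harmon. Anal., 25 (2008).

\bibitem{Don} D. L. Donoho, {\em Neighborly polytopes and sparse solution of underdetermined linear equations}, Technical report, Stanford University, 2005.

\bibitem{DJM} D. L. Donoho, A. Javanmard, and A. Montanari, {\em Information-theoretically optimal compressed sensing via spatial coupling and approximate message passing}, IEEE Trans. Inform. Theory, 59 (2013).

\bibitem{DMT} C. Dwork, F. McSherry, and K. Talwar, {\em The price of privacy and the limits of LP decoding}, Proc. STOC, 2007.

\bibitem{EHK} J. S. Ellenberg, C. Hall, and E. Kowalski, {\em Expander graphs, gonality, and variation of Galois representations}, Duke Math. J., 161 (2012).

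\bibitem{FK} H. M. Farkas and I. Kra, {\em Riemann Surfaces}, 2nd ed., Springer, 1992.

\bibitem{FJMP} M. Fickus, J. Jasper, D. G. Mixon, and J. Peterson, {\em Group-theoretic constructions of erasure-robust frames}, arXiv:1210.0139.

\bibitem{FM} M. Fickus and D. G. Mixon, {\em Numerically erasure-robust frames}, Linear Algebra Appl., 437 (2012).

\bibitem{GG} A. Yu. Garnaev and E. D. Gluskin, {\em The widths of a Euclidean ball}, Dokl. Akad. Nauk SSSR, 277 (1984).

\bibitem{Gop} V. D. Goppa, {\em Codes on algebraic curves}, Dokl. Akad. Nauk SSSR, 259 (1981).

\bibitem{GLR} V. Guruswami, J. R. Lee, and A. Razborov, {\em Almost Euclidean subspaces of $\ell_1^N$ via expander codes}, Combinatorica, 30 (2010); arXiv:0709.0887.

\bibitem{GZ} V. Guruswami and D. Zuckerman, {\em Robust Fourier and polynomial curve fitting}, Proc. FOCS, 2016.

\bibitem{Kar} Z. S. Karnin, {\em Deterministic construction of a high dimensional $\ell_p$ section in $\ell_1^n$ for any $p<2$}, Proc. STOC, 2011.

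\bibitem{Kas} B. S. Kashin, {\em The widths of certain finite-dimensional sets and classes of smooth functions}, Izv. Akad. Nauk SSSR Ser. Mat., 41 (1977).

\bibitem{KMSSZ} F. Krzakala, M. M\'ezard, F. Sausset, Y. F. Sun, and L. Zdeborov\'a, {\em Statistical-physics-based reconstruction in compressed sensing}, Phys. Rev. X, 2 (2012).

\bibitem{LY} P. Li and S.-T. Yau, {\em A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math., 69 (1982).

\bibitem{MS} P. McMullen and G. C. Shephard, {\em Diagrams for centrally symmetric polytopes}, Mathematika, 15 (1968).

\bibitem{SV} A. N. Skorobogatov and S. G. Vl\u{a}du\c{t}, {\em On the decoding of algebraic-geometric codes}, IEEE Trans. Inform. Theory, 36 (1990).

\bibitem{Wan} Y. Wang, {\em Random matrices and erasure robust frames}, arXiv:1403.5969.

\bibitem{WB} L. R. Welch and E. R. Berlekamp, {\em Error correction for algebraic block codes}, U.S. Patent 4,633,470, 1986.

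\bibitem{Wol} J. K. Wolf, {\em Redundancy, the discrete Fourier transform, and impulse noise cancellation}, IEEE Trans. Commun., 31 (1983).

\end{thebibliography}

\end{document}
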